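# Lossless Strichartz and uniform Sobolev estimates for scattering by arbitrary planar screens

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schrödinger, wave and Helmholtz equations in $\mathbb R^n\setminus\Gamma$, $n\ge2$, where the sound-soft or sound-hard screen $\Gamma$ is any closed subset of a hyperplane. We prove that the global Strichartz estimates of free space hold without loss, Keel–Tao endpoints included, with constants independent of $\Gamma$. For the Schrödinger equation the screen may also change with time, and every solution scatters. We determine exactly which $L^p$–$L^q$ resolvent estimates hold for all screens, and find a range strictly smaller than the free one. For $n\ge3$ we also exhibit a compact screen for which the dispersive estimate fails. The main tool is an extension of Dirichlet–Neumann bracketing to complex energies.

## 1. Introduction

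Let $\Gamma$, the *screen*, be a closed subset of the hyperplane $P=\{x=(x',y)\in\mathbb R^n:y=0\}$, $n\ge2$. Let $A$ be $-\Delta$ in $\mathbb R^n\setminus\Gamma$, with the Dirichlet (*sound-soft*) or Neumann (*sound-hard*) condition on $\Gamma$. When $\Gamma$ is empty one has the Strichartz estimates [16]
$$\|e^{-itA}f\|_{L^q_tL^r_x}\le C\|f\|_2,\qquad \frac2q+\frac nr=\frac n2,\tag{1.1}$$
$$\|e^{-it\sqrt A}f\|_{L^q_tL^r_x}\le C\|A^{s/2}f\|_2,\qquad \frac2q+\frac{n-1}r\le\frac{n-1}2,\quad s=\frac n2-\frac nr-\frac1q.\tag{1.2}$$
Here $2\le q\le\infty$ and $2\le r<\infty$. We call these pairs *admissible* and *wave admissible*, respectively. One also has the uniform Sobolev estimates [17, 11, 19]
$$\|(A-z)^{-1}\|_{L^p\to L^q}\le C|z|^{\frac n2(\frac1p-\frac1q)-1},\qquad z\in\mathbb C\setminus[0,\infty),\tag{1.3}$$
for $1<p<\frac{2n}{n+1}$, $\frac{2n}{n-1}<q<\infty$ and $\frac2{n+1}\le\frac1p-\frac1q\le\frac2n$.

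It is a long-standing problem to decide which obstacles preserve these estimates. For screens the answer has, to our knowledge, been unknown even for a disc or a square in $\mathbb R^3$. We settle the problem for every planar screen, including fractal and unbounded ones. Writing
$$p_*=\frac{2(n+1)}{n+3},\qquad q_*=p_*'=\frac{2(n+1)}{n-1},$$
we show that:

1. (1.1), its inhomogeneous versions, and (1.2) hold for every $\Gamma$, with constants independent of $\Gamma$ (Theorems 5.1 and 5.4);
2. the Schrödinger estimates keep the same constants if $\Gamma$ is replaced any number of times during the evolution, and the wave operator is then unitary (Theorems 5.1 and 5.2);
3. for $1<p,q<\infty$, (1.3) holds for every screen if and only if $p\le p_*$, $q\ge q_*$ and $\frac1p-\frac1q\le\frac2n$ (Theorems 4.1 and 6.2);
4. for $n\ge3$, the dispersive estimate from which (1.1) is usually derived fails for a compact screen (Theorem 6.2).

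Among earlier results, lossless estimates outside smooth strictly convex obstacles are due to Smith and Sogge [24] and Ivanovici [14]. Ivanovici and Lebeau [15] showed that the dispersive estimate nevertheless fails outside a ball when $n\ge4$. For smooth nontrapping obstacles, scale-invariant estimates are known for a restricted set of exponents [3].

Closest to our setting is the work of Baskin, Marzuola and Wunsch [2], who prove (1.1) outside nontrapping polygons in the plane. They exclude three collinear vertices, and hence already two collinear slits. Their estimates are global in time for the Dirichlet condition only, and they pose the Neumann case as an open problem. Our results remove both restrictions for obstacles contained in a line.

For penetrable obstacles, Erdoğan, Goldberg and Green [8] obtain non-endpoint estimates for compactly supported measure potentials of dimension greater than $n-1-\frac1{n-1}$. Cossetti and Krejčiřík [6] obtain weighted $L^2$ resolvent bounds in a half-space, under conditions on the Robin coefficient and its derivatives. Global estimates for time-dependent potentials typically need smallness [22] or structure such as periodicity [10].

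We construct no parametrix. We use instead that the symbol of the half-space Dirichlet-to-Neumann map takes its values in a quadrant. This is the source of the coercivity of integral operators on flat screens, found by Ha-Duong [12] and made explicit by Chandler-Wilde and Hewett [4], who carried it to arbitrary closed subspaces and fractal screens in [5]. Related positivity in the time domain is used by Lebeau and Schatzman [20] and by Harrop-Griffiths, Killip and Visan [13]. The space-time boundary norm in §5 was used by Audiard [1] to estimate solutions with prescribed boundary data; see also [9]. The further step here is a bound for the resolvent in terms of the Dirichlet and Neumann half-space resolvents alone, which loses nothing at the endpoints.

The argument allows any nonnegative boundary condition on one hyperplane, and both restrictions matter. Two parallel sound-soft hyperplanes support guided waves, as does the attractive condition $\partial_yu=-u$. These waves disperse as in dimension $n-1$, so (1.1) fails for $r>2$.

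Section 2 fixes notation and recalls the free estimates. Section 3 proves the bracketing inequality, which we apply to resolvents in §4 and to evolution equations in §5. The counterexamples are in §6, and §7 gives some examples.

## 2. Preliminaries

Inner products are linear in the first argument, and Fourier transforms are unitary. The constants $C,c>0$ depend only on $n$ and the Lebesgue exponents.

### 2.1. Boundary conditions and screens

Let $\gamma:H^1(\mathbb R^n_+)\to H^{1/2}(P)$ be the trace. A *boundary form* is a lower semicontinuous quadratic form $b:H^{1/2}(P)\to[0,\infty]$. The form
$$\|\nabla u\|_2^2+b[\gamma u]$$
is closed and densely defined in $L^2(\mathbb R^n_+)$. We denote its operator by $A_b$ and put $R_b(z)=(A_b-z)^{-1}$. Note that $A_b$ is injective. The choice $b=0$ gives the Neumann operator $A_N$. The choice $b[\phi]=\infty$ for all $\phi\ne0$ gives the Dirichlet operator $A_D$. Every measurable $\sigma:P\to[0,\infty]$ gives a *Robin form* $b[\phi]=\int\sigma|\phi|^2$.

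The sound-soft and sound-hard operators are defined by the form $\|\nabla u\|_2^2$ on $H^1_0(\mathbb R^n\setminus\Gamma)$ and $W^{1,2}(\mathbb R^n\setminus\Gamma)$, respectively. We split functions into parts even and odd in $y$, and use the trace descriptions of these spaces (cf. [5, §2]).

- The sound-soft operator becomes $A_b\oplus A_D$, where $b=0$ on the closure of $C_c^\infty(P\setminus\Gamma)$ in $H^{1/2}(P)$, and $b=\infty$ elsewhere.
- The sound-hard operator becomes $A_N\oplus A_b$, where $b$ is the Robin form with $\sigma=0$ on $\Gamma$ and $\sigma=\infty$ off $\Gamma$.

It therefore suffices to prove our estimates for the operators $A_b$.

We call $b$ *dominated* if $|e^{-tA_b}f|\le e^{-tA_N}|f|$ for all $f$ and $t>0$. Robin forms and the forms of screens are dominated, by the ideal criterion [21, Chapter 2]. Dilations preserve both the class of boundary forms and the subclass of dominated ones.

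Every boundary form is the increasing limit, as $m\to\infty$, of the bounded forms
$$b^m[\phi]=\inf_\psi\big(b[\psi]+m\|\phi-\psi\|_{H^{1/2}}^2\big).\tag{2.1}$$
Increasing convergence of closed forms to a densely defined limit implies strong resolvent convergence [23], and hence strong convergence of the unitary groups.

### 2.2. Estimates in free space

We need three known results in $\mathbb R^n$.

**(F1)** For admissible $(q,r)$ and $(\tilde q,\tilde r)$, the map $F\mapsto\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds$ is bounded from $L^{\tilde q'}L^{\tilde r'}$ to $L^qL^r$ [16].

**(F2)** For wave admissible $(q,r)$ and real $\chi\in C_c^\infty(0,\infty)$, the map
$$F\mapsto\int_{-\infty}^t\chi(|D|)^2\frac{\sin((t-s)|D|)}{|D|}F(s)\,ds$$
is bounded from $L^{q'}L^{r'}$ to $L^qL^r$. This is [16, Theorem 1.2] combined with Bernstein's inequality.

**(F3)** Estimate (1.3) holds for $q=p'<\infty$ and $\frac2{n+1}\le\frac1p-\frac1{p'}\le\frac2n$ ([17]; see [19] for $n=2$).

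The bounds (F1) and (F2) are unchanged if a factor $e^{-\varepsilon(t-s)}$, $\varepsilon>0$, is inserted, because $e^{-\varepsilon|t-s|}$ is an average of the modulations $e^{i\lambda(t-s)}$. By even and odd extension, all three results hold for $A_N$ and $A_D$.

## 3. Dirichlet–Neumann bracketing at complex energies

For $z<0$ it is classical that $R_D(z)\le R_b(z)\le R_N(z)$. We now prove a substitute that is valid up to the spectrum. We state it first for a family of ordinary differential equations, so that time can be one of the tangential variables.

Let $Z\subset\mathbb R^m$ be measurable, and let $w:Z\to\mathbb C$ be measurable with $\operatorname{Im}w\ge\varepsilon>0$. Let $\kappa=\sqrt{-w}$ be the root with $\operatorname{Re}\kappa>0>\operatorname{Im}\kappa$. Then
$$\operatorname{Re}\big((e^{i\pi/4}\kappa)^{\pm1}\big)\ge\frac{|\kappa|^{\pm1}}{\sqrt2},\qquad \operatorname{Im}w\le2|\kappa|\operatorname{Re}\kappa.\tag{3.1}$$
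Put $\|\psi\|_\pm^2=\int_Z|\kappa|^{\pm1}|\psi|^2$. On $\mathcal H=L^2(Z\times(0,\infty))$, let $r_D$ and $r_N$ be the inverses of $-\partial_y^2-w$ with the Dirichlet and Neumann conditions at $y=0$. For $f\in\mathcal H$ define
$$a_f=\int_0^\infty e^{-\kappa y}f\,dy,\qquad \tilde a_f=\int_0^\infty e^{-\bar\kappa y}f\,dy,$$
$$E(f)=2\sqrt2\,|\langle(r_N-r_D)f,f\rangle|+8\operatorname{Im}\langle r_Df,f\rangle.$$
By Cauchy–Schwarz and (3.1), $\|a_f\|_-$ and $\|\tilde a_f\|_-$ are at most $\varepsilon^{-1/2}\|f\|$.

Suppose that $u\in\mathcal H$ solves $-\partial_y^2u-wu=f$, and write $\phi=u|_{y=0}$ and $\beta=\partial_yu|_{y=0}$. Solving the equation on each half-line gives
$$u=r_Df+\phi e^{-\kappa y},\qquad \beta=a_f-\kappa\phi,\qquad \langle u-r_Df,g\rangle=\int_Z\phi\,\overline{\tilde a_g}\quad(g\in\mathcal H).\tag{3.2}$$

**Lemma 3.1.** *Both $\|a_f\|_-^2$ and $\|\tilde a_f\|_-^2$ are at most $E(f)$.*

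*Proof.* Let $v=r_Df$ and put
$$d^2=\operatorname{Im}\langle v,f\rangle=\iint\operatorname{Im}w\,|v|^2.$$
Two integrations by parts give $a_f=\partial_yv|_{y=0}$ and
$$a_f-\tilde a_f=2i\operatorname{Im}w\int_0^\infty e^{-\bar\kappa y}v\,dy.$$
By Cauchy–Schwarz and (3.1),
$$|a_f-\tilde a_f|^2\le\frac{2(\operatorname{Im}w)^2}{\operatorname{Re}\kappa}\int_0^\infty|v|^2\,dy\le4|\kappa|\operatorname{Im}w\int_0^\infty|v|^2\,dy.$$
Thus $\|a_f-\tilde a_f\|_-\le2d$.

Taking $\beta=0$ in (3.2) gives
$$J:=\langle(r_N-r_D)f,f\rangle=\int_Z\kappa^{-1}a_f\overline{\tilde a_f}.$$
If $a$ is either $a_f$ or $\tilde a_f$, then (3.1) yields
$$\frac{\|a\|_-^2}{\sqrt2}\le\Big|\int_Z\kappa^{-1}|a|^2\Big|\le|J|+2d\|a\|_-.$$
Since $2\sqrt2\,d\|a\|_-\le\frac12\|a\|_-^2+4d^2$, we obtain $\|a\|_-^2\le2\sqrt2|J|+8d^2$. ∎

**Lemma 3.2.** *In (3.2), suppose that $\beta\bar\phi\in L^1(Z)$ and $\int_Z\beta\bar\phi\ge0$. Then*
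$$\|\phi\|_+^2\le2E(f),\qquad \|\beta\|_-^2\le9E(f),\qquad |\langle u-r_Df,g\rangle|^2\le2E(f)E(g).\tag{3.3}$$
*In particular,*
$$|\langle u,f\rangle|\le4|\langle r_Nf,f\rangle|+17|\langle r_Df,f\rangle|.\tag{3.4}$$

*Proof.* By (3.2), $\kappa|\phi|^2+\beta\bar\phi=a_f\bar\phi$. Hence $|\kappa||\phi|^2\le|a_f|^2/|\kappa|+2|\beta\phi|$, so $\|\phi\|_+$ is finite. Integrate the identity, multiply by $e^{i\pi/4}$ and take real parts. By (3.1) and the hypothesis,
$$\frac{\|\phi\|_+^2}{\sqrt2}\le\|a_f\|_-\|\phi\|_+.$$
Now (3.3) follows from Lemma 3.1 and (3.2). For (3.4), take $g=f$ and note that $1+4+8\sqrt2<17$. ∎

**Theorem 3.3.** *For every boundary form $b$, every $z\in\mathbb C\setminus[0,\infty)$ and every $f\in L^2(\mathbb R^n_+)$,*
$$|\langle R_b(z)f,f\rangle|\le4|\langle R_N(z)f,f\rangle|+17|\langle R_D(z)f,f\rangle|.$$

*Proof.* By taking adjoints, and by continuity, we may assume $\operatorname{Im}z>0$. Let $u=R_b(z)f$ and take Fourier transforms in $x'$. This is the situation above, with $Z=\mathbb R^{n-1}$ and $w=z-|\xi|^2$. For almost every $\xi$,
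$$\beta\bar\phi=\int_0^\infty\big(\hat f\,\overline{\hat u}+w|\hat u|^2-|\partial_y\hat u|^2\big)\,dy.$$
The right side is integrable in $\xi$ because $u\in H^1$. Its integral is
$$\langle f,u\rangle+z\|u\|_2^2-\|\nabla u\|_2^2=b[\gamma u]\ge0.$$
So (3.4) applies. ∎

From now on we identify functions with their tangential Fourier transforms when using $\|\cdot\|_\pm$ and $E$.

## 4. Uniform Sobolev estimates

**Theorem 4.1.** *Let $1<p\le p_*$, $q_*\le q<\infty$ and $\frac1p-\frac1q\le\frac2n$. Suppose that $q=p'$ or that $b$ is dominated. Then $A_b$ satisfies (1.3), with $C$ independent of $b$.*

*Proof.* The case $q=p'$ follows from Theorem 3.3, (F3) and polarisation.

Let $b$ be dominated. By dilation we may take $|z|=1$. Domination and the Sobolev embedding show that $K=R_b(-1)$ is bounded from $L^{p_1}$ to $L^{p_2}$, uniformly in $b$, whenever $1<p_1\le p_2<\infty$ and $\frac1{p_1}-\frac1{p_2}\le\frac2n$. The resolvent identity gives
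$$R_b(z)=K+(z+1)K^2+(z+1)^2KR_b(z)K.$$
The first two terms map $L^p$ to $L^q$. The last acts through $L^p\to L^{p_*}\to L^{q_*}\to L^q$, where the middle step is the case already proved. ∎

**Corollary 4.2.** *Every $A_b$ has purely absolutely continuous spectrum. If $b$ is dominated and $q_*\le q\le\infty$, then for bounded Borel functions $m$,*
$$\|m(\sqrt{A_b})\|_{L^2\to L^q}^2\le C\int_0^\infty|m(\lambda)|^2\lambda^{n-1-2n/q}\,d\lambda.$$

*Proof.* Let $f\in L^2\cap L^{p_*}$. By Stone's formula, Theorem 4.1 and the injectivity of $A_b$, the spectral measure of $f$ for $\sqrt{A_b}$ has a density bounded by $C\lambda^{n-1-2n/q_*}\|f\|_{p_*}^2$. This gives the first claim, and the second for $q=q_*$ by duality.

For $q>q_*$, apply the same bound on each interval $[\lambda_0,2\lambda_0]$ to $e^{-A_b/\lambda_0^2}f$. By domination, the $L^{p_*}$ norm of this function is at most $C\lambda_0^{n/q_*-n/q}\|f\|_{q'}$. ∎

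## 5. Strichartz estimates for fixed and moving screens

### 5.1. The Schrödinger equation

Call a family $(b_t)_{t\ge0}$ of boundary forms *stepwise* if it is piecewise constant, with finitely many jumps in each bounded interval. Composing the corresponding groups gives a unitary propagator $U(t)$, with $U(0)=I$, for the equation $i\partial_tu=A_{b_t}u$. A fixed screen corresponds to a constant family.

**Theorem 5.1.** *Let $(q,r)$ and $(\tilde q,\tilde r)$ be admissible. For every stepwise family,*
$$\Big\|U(t)u_0+i\int_0^tU(t)U(s)^*F(s)\,ds\Big\|_{L^q((0,\infty);L^r)}\le C\big(\|u_0\|_2+\|F\|_{L^{\tilde q'}L^{\tilde r'}}\big),$$
*with $C$ independent of the family. For $n\ge3$ this includes $q=\tilde q=2$.*

*Proof.* It suffices to prove the estimate on $[0,T]$ with a constant independent of $T$, so we set $b_t=0$ for $t\notin[0,T]$. By (2.1) and lower semicontinuity of the norms, we may assume that each $b_t$ is bounded. Then $U(t)U(s)^*$ is bounded on $H^1(\mathbb R^n_+)$ uniformly in $t,s\in\mathbb R$. We use this last bound only qualitatively.

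For $F\in C_c(\mathbb R;H^1)$ and $0<\varepsilon\le1$, put
$$u^\varepsilon(t)=i\int_{-\infty}^te^{-\varepsilon(t-s)}U(t)U(s)^*F(s)\,ds\in L^2(\mathbb R;H^1).$$
Define $\beta^\varepsilon\in L^2(\mathbb R;H^{-1/2}(P))$ by $\langle\beta^\varepsilon(t),\psi\rangle=b_t(\gamma u^\varepsilon(t),\psi)$. In the weak sense,
$$(-\Delta-i\partial_t-i\varepsilon)u^\varepsilon=F,\qquad \partial_yu^\varepsilon|_{y=0}=\beta^\varepsilon.$$
The Fourier transform in $(t,x')$ puts us in the setting of §3, with $Z=\mathbb R^n$ and
$$w=-\tau-|\xi|^2+i\varepsilon.\tag{5.1}$$
By Plancherel's theorem, the integral in the hypothesis of Lemma 3.2 converges absolutely and equals $\int b_t[\gamma u^\varepsilon(t)]\,dt\ge0$.

Here $r_D$ and $r_N$ are the damped retarded solution operators for $A_D$ and $A_N$. So (3.3) and §2.2 give, for $F,G\in C_c^\infty(\mathbb R\times\mathbb R^n_+)$,
$$|\langle u^\varepsilon,G\rangle|\le|\langle r_DF,G\rangle|+\sqrt{2E(F)E(G)}\le C\|F\|_{L^{\tilde q'}L^{\tilde r'}}\|G\|_{L^{q'}L^{r'}}.$$
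Letting $\varepsilon\to0$ and using density proves the inhomogeneous estimate.

For the homogeneous estimate, fix a smooth nondecreasing $\rho$ with $\rho=0$ for $t\le-1$ and $\rho=1$ for $t\ge0$. The source $F=-i\rho'(t)U(t)u_0$ produces the solution $\rho(t)U(t)u_0$. The case $(\tilde q,\tilde r)=(\infty,2)$ now completes the proof. ∎

Next we compare $U(t)$ with the Neumann evolution, by means of the 2-variation norm introduced into dispersive estimates by Koch and Tataru [18].

**Theorem 5.2.** *For a stepwise family, let $W(t)=e^{itA_N}U(t)$. Then for all $0\le s_0<\dots<s_J$,*
$$\sum_{k=1}^J\|(W(s_k)-W(s_{k-1}))u_0\|_2^2\le C\|u_0\|_2^2,\tag{5.2}$$
*with an absolute constant $C$. As $t\to\infty$, $W(t)$ converges strongly to a unitary operator.*

*Proof.* For functions on $\mathbb R\times P$ put
$$\|G\|_X^2=\int\big|\tau+|\xi|^2\big|^{1/2}|\hat G|^2\,d\tau\,d\xi.$$
For disjoint time intervals $I_k$ we claim that
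$$\Big\|\sum_k1_{I_k}G_k\Big\|_X^2\le C\sum_k\|G_k\|_X^2.\tag{5.3}$$
After fixing $\xi$ and multiplying by $e^{it|\xi|^2}$, this becomes the same inequality in $\dot H^{1/4}(\mathbb R)$. The squared norm there is a multiple of
$$\iint\frac{|g(t)-g(s)|^2}{|t-s|^{3/2}}\,dt\,ds.$$
For $g=\sum1_{I_k}g_k$, the pairs $(t,s)$ lying in a common $I_k$ contribute at most $C\sum\|g_k\|^2_{\dot H^{1/4}}$. The other pairs contribute at most
$$C\sum_k\int_{I_k}\frac{|g_k(t)|^2}{\operatorname{dist}(t,\partial I_k)^{1/2}}\,dt,$$
which obeys the same bound by the fractional Hardy inequality. This proves (5.3).

Let $\mathcal D\subset L^2(\mathbb R^n_+)$ be the dense set of functions whose Fourier–cosine transform $\tilde v(\xi,\eta)$ lies in $C_c^\infty(\{\eta>0\})$. For $v\in\mathcal D$, the function $G_v=\gamma e^{-itA_N}v$ is Schwartz. The substitution $\tau=-|\xi|^2-\eta^2$ gives $\|G_v\|_X^2=2\|v\|_2^2$.

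Make the reductions of the previous proof, with $T=s_J$, and let $u_0\in H^1$. The source $F=-i\rho'e^{-\varepsilon t}U(t)u_0$ produces $u^\varepsilon=\rho e^{-\varepsilon t}U(t)u_0$. Hence $\beta^\varepsilon=\rho e^{-\varepsilon t}\beta$, where $\beta$ is the normal derivative of $U(t)u_0$. Since $E(F)\le C\|F\|_{L^1L^2}^2$, (3.3) gives $\|\beta^\varepsilon\|_-\le C\|u_0\|_2$. Moreover,
$$\frac d{dt}\langle W(t)u_0,v\rangle=-i\langle\beta(t),G_v(t)\rangle.$$
Integrate over $I_k=(s_{k-1},s_k)$ with $v=v_k\in\mathcal D$, and sum over $k$. Approximating $\beta$ by $\beta^\varepsilon$ and using $|\kappa|\le|\tau+|\xi|^2|^{1/2}+\varepsilon^{1/2}$, we obtain
$$\Big|\sum_k\langle(W(s_k)-W(s_{k-1}))u_0,v_k\rangle\Big|\le C\|u_0\|_2\Big\|\sum_k1_{I_k}G_{v_k}\Big\|_X.\tag{5.4}$$
This inequality passes to unbounded forms and to all $u_0\in L^2$. With (5.3) and duality it gives (5.2), which in turn forces $W(t)u_0$ to converge.

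For $v\in\mathcal D$ and $t'>t$, (5.4) and (5.3) also give
$$\|(W(t')-W(t))^*v\|_2\le C\|\rho(\cdot-t)G_v\|_X\to0\qquad(t\to\infty).$$
So the adjoints converge strongly too, and the limit is unitary. ∎

Since these bounds are uniform, we can pass to screens in arbitrary motion. The following is a space-time analogue of the limiting geometry construction in [5, §7].

**Proposition 5.3.** *Let $\Sigma_1\supset\Sigma_2\supset\cdots$ be measurable subsets of $[0,\infty)\times P$, each with stepwise time slices. Let $U_j$ be the propagator for the Robin coefficient equal to $\infty$ on $\Sigma_j$ and to $0$ elsewhere. Then $U_j(t)$ converges strongly to a unitary operator $U(t)$, locally uniformly in $t$. Theorems 5.1 and 5.2 hold for $U$.*

*Proof.* We may intersect each $\Sigma_j$ with $\{t\le T\}$. Take $\varepsilon=1$ in (5.1). Then $|\kappa|\ge1$, so the Hilbert space with norm $\|\cdot\|_+$ embeds in $L^2(\mathbb R\times P)$. Let $V_j$ be its closed subspace of functions vanishing almost everywhere on $\Sigma_j$. These subspaces increase with $j$. For $u_0\in H^1$, take the source $F=-i\rho'e^{-t}e^{-itA_N}u_0$, which does not depend on $j$.

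For the bounded coefficient $m1_{\Sigma_j}$ we have $\beta=m1_{\Sigma_j}\phi$. So (3.2) gives
$$\int\kappa\hat\phi\,\overline{\hat\psi}=\int a_F\,\overline{\hat\psi},\qquad\psi\in V_j.\tag{5.5}$$
By (3.3), both $\|\phi\|_+$ and $m\int_{\Sigma_j}|\phi|^2$ are bounded uniformly in $m$. As $m\to\infty$, the propagators converge to $U_j$ by §2.1, and a subsequence of the traces converges weakly to a solution $\phi_j\in V_j$ of (5.5). Thus
$$\rho e^{-t}U_j(t)u_0=r_DF+\phi_je^{-\kappa y}.$$

The form in (5.5) is coercive by (3.1), so $(\phi_j)$ converges by Céa's lemma. By (3.2), Lemma 3.1 and the bound $E(G)\le C\|G\|_{L^1L^2}^2$,
$$\sup_{t\ge0}e^{-t}\|(U_j(t)-U_k(t))u_0\|_2\le C\|\phi_j-\phi_k\|_+.$$
This proves strong convergence. Time reversal and complex conjugation give the same conclusion for $U_j(T)^*$, so the limit is unitary. The estimate of Theorem 5.1 and (5.4) pass to the limit, and (5.4) implies Theorem 5.2. ∎

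### 5.2. The wave equation

**Theorem 5.4.** *If $b$ is dominated, then $A=A_b$ satisfies (1.2) for every wave admissible pair, with $C$ independent of $b$.*

*Proof.* Domination gives Gaussian heat kernel bounds with constants depending only on $n$. The spectral multiplier theorem [7] therefore gives, for a smooth dyadic partition of unity and $2\le r<\infty$,
$$\|u\|_r^2\le C\sum_{j\in\mathbb Z}\|\varphi(2^{-j}\sqrt A)u\|_r^2.$$
By Minkowski's inequality and dilation, it suffices to consider $f=1_I(\sqrt A)f$, where $I=[\frac12,2]$.

Let $F_0$ be a finite sum of products of test functions in $t$ and in $x$, and put $F=e^{-A}F_0$. By domination,
$$\|F\|_Y:=\|F\|_{L^{q'}L^{r'}}+\|F\|_{L^{q'}L^2}\le C\|F_0\|_{L^{q'}L^{r'}}.$$
Since $\|e^Af\|_2\le e^4\|f\|_2$, duality reduces the theorem to
$$\Big\|1_I(\sqrt A)\int e^{it\sqrt A}F(t)\,dt\Big\|_2^2\le C\|F\|_Y^2.\tag{5.6}$$

Let $\tilde F(\tau)=\int e^{it\tau}F(t)\,dt$. Choose a real $\psi\in C_c^\infty(\frac14,4)$ equal to $1$ on $I$, and set
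$$Q_b^\varepsilon=\int\psi(\tau)^2\big\langle R_b((\tau+i\varepsilon)^2)\tilde F(\tau),\tilde F(\tau)\big\rangle\,d\tau.$$
For $\lambda,\tau>0$, the kernel $\operatorname{Im}(\lambda^2-(\tau+i\varepsilon)^2)^{-1}$ is positive and converges to $\frac\pi{2\lambda}\delta(\tau-\lambda)$. By the spectral theorem and Fatou's lemma, the left side of (5.6) is at most $C\liminf_{\varepsilon\to0}\operatorname{Im}Q_b^\varepsilon$.

Apply (3.4) with $Z=(\frac14,4)\times\mathbb R^{n-1}$ and $w=(\tau+i\varepsilon)^2-|\xi|^2$. Its hypothesis follows by integrating over $\tau$ the identity in the proof of Theorem 3.3. We obtain
$$|Q_b^\varepsilon|\le4|Q_N^\varepsilon|+17|Q_D^\varepsilon|.$$
After even or odd extension, $Q_N^\varepsilon$ and $Q_D^\varepsilon$ are, up to a constant, quadratic forms of the free multiplier
$$m_\varepsilon(\tau,\eta)=\frac{\psi(\tau)^2}{|\eta|^2-(\tau+i\varepsilon)^2}=\psi(\tau)^2\int_0^\infty e^{it\tau-\varepsilon t}\frac{\sin(t|\eta|)}{|\eta|}\,dt,\qquad\eta\in\mathbb R^n.$$

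Choose $\chi$ in (F2) equal to $1$ on $[\frac18,8]$. The part $\chi(|\eta|)^2m_\varepsilon$ is the damped operator of (F2), composed with convolution in $t$ by a Schwartz function. It therefore maps $L^{q'}L^{r'}$ to $L^qL^r$, uniformly in $\varepsilon$.

The remaining part has compact support in $\tau$. It and its $\tau$-derivatives are bounded uniformly in $\eta$ and in small $\varepsilon$. So it is convolution in $t$ with operators of $L^2$ norm $O((1+|t|)^{-2})$, and it maps $L^{q'}L^2$ to $L^qL^2$. Hence $|Q_b^\varepsilon|\le C\|F\|_Y^2$, which proves (5.6). ∎

## 6. Which estimates can a screen destroy?

We now show that the range in Theorem 4.1 is sharp. The screens we use are Fresnel zone plates, which turn the wave from a distant point source into a parallel beam or refocus it at a second point.

In this section $A^\Gamma$ is the sound-soft operator in $L^2(\mathbb R^n)$, $G_\Gamma(z)$ is its resolvent, and $G_0(z)$ is the free resolvent.

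**Lemma 6.1.** *There is $c_0>0$ with the following property. For each large $L$, and in each of the two cases below, there are a compact screen $\Gamma$ and $f,g\in C_c^\infty(\mathbb R^n)$ such that*
$$|\langle G_\Gamma(1+i\varepsilon)f,g\rangle|\ge c_0$$
*for all sufficiently small $\varepsilon>0$. Here $f$ is a translate of a fixed function, supported off $P$, and:*

*(a) $\|g\|_{q'}\le CL^{\frac{n-1}2-\frac{n+1}q}$ for $1\le q\le\infty$; or*

*(b) $g(x',y)=\overline{f(x',-y)}$, and the supports of $f$ and $g$ are at distance at least $L$.*

*Proof. Step 1: the integral equation.* Let $z=1+i\varepsilon$ and $\kappa=\sqrt{|\xi|^2-z}$. Put $g_1=\gamma G_0(z)f$ and $g_2=\gamma G_0(\bar z)g$.

The function $v=(G_0(z)-G_\Gamma(z))f\in H^1(\mathbb R^n)$ solves $(-\Delta-z)v=0$ off $\Gamma$. Hence $\hat v=\hat\mu\,e^{-\kappa|y|}/(2\kappa)$, where $\mu$ belongs to the space $H^{-1/2}_\Gamma$ of elements of $H^{-1/2}(P)$ supported in $\Gamma$. The trace of $G_\Gamma(z)f$ annihilates this space, which gives the single-layer equation (cf. [5, §3])
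$$\int\frac{\hat\mu\,\overline{\hat\psi}}{2\kappa}\,d\xi=\langle g_1,\psi\rangle,\qquad\psi\in H^{-1/2}_\Gamma.$$
Also $\langle v,g\rangle=\langle\mu,g_2\rangle$. Taking $\psi=\mu$ and using (3.1) gives $|\langle\mu,g_1\rangle|\ge\frac13\|\mu\|_-^2$. Consequently, for every nonzero $\psi\in H^{-1/2}_\Gamma$ and every $\chi\in C_c^\infty(P)$ equal to $1$ near $\Gamma$,
$$\|\mu\|_-\ge\frac{|\langle g_1,\psi\rangle|}{\|\psi\|_-},\qquad |\langle v,g\rangle|\ge\|\mu\|_-\Big(\tfrac13\|\mu\|_--\|\chi(g_1-g_2)\|_+\Big).\tag{6.1}$$
We will place $\Gamma$ where $g_1$ and $g_2$ nearly agree.

*Step 2: the sources.* Put $\nu=(n-1)/2$, $\xi_0=\frac35e_1\in\mathbb R^{n-1}$ and $\omega=(\xi_0,\frac45)$. Choose a radial $f_0\in C_c^\infty$ such that $G_0(1+i0)f_0$ is a nonzero multiple of the outgoing fundamental solution for large $|x|$. Normalise it so that
$$G_0(1+i0)f_0=|x|^{-\nu}e^{i|x|}+O(|x|^{-\nu-1}).$$
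The gradient of the remainder obeys the same bound. Let $f=f_0(\cdot+L\omega)$, and define $\varphi_1(s)=|(s,0)+\omega|$ and $a=\varphi_1^{-\nu}$ for $s\in\mathbb R^{n-1}$. Fix a ball $B$ centred at $0$ such that $|\nabla\varphi_1-\xi_0|\le\frac1{10}$ on $3B$.

In case (b), $g$ is already prescribed and $g_2=\overline{g_1}$. We put $\varphi_2=-\varphi_1$.

In case (a), put $\varphi_2(s)=-\xi_0\cdot s$ and $\omega^*=(-\xi_0,\frac45)$. Choose $a_0\in C_c^\infty(\mathbb R^{n-1})$ equal to $a$ on $3B$, and $\chi_0\in C_c^\infty(\mathbb R)$ with $\chi_0(0)=1$. Set
$$h_L(x)=L^{-\nu}e^{i\omega^*\cdot x}\,a_0\Big(\frac{x'+\frac54y\xi_0}L\Big)\chi_0\Big(\frac y{L^2}\Big),\qquad g=(-\Delta-1)h_L.$$
The factor involving $a_0$ is constant in the direction $\omega^*$. Therefore $g=O(L^{-\nu-2})$, and its support has measure $O(L^{n+1})$. This gives the bound in (a). Moreover $G_0(1-i0)g=h_L$.

As $\varepsilon\to0$, the functions $G_0(z)f$ and $G_0(\bar z)g$ converge locally in $C^1$. So in both cases, for $\varepsilon$ small depending on $L$, we have $\langle G_0(z)f,g\rangle=O(L^{-\nu})$ and
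$$g_j(x')=L^{-\nu}\big(a(x'/L)e^{iL\varphi_j(x'/L)}+O(L^{-1})\big)\quad\text{on }3LB,\tag{6.2}$$
with the error measured in $C^1$.

*Step 3: the screen.* Let $\theta(x')=L(\varphi_1-\varphi_2)(x'/L)$, so that $1\le\partial_1\theta\le|\nabla\theta|\le2$ on $3LB$. For $0<\delta<\frac13$ define
$$\Gamma=\{x'\in L\overline B:\operatorname{dist}(\theta(x'),2\pi\mathbb Z)\le\delta\}.$$
For large $L$ this set has measure comparable to $\delta L^{n-1}$. The same holds if $B$ and $\delta$ are multiplied by factors in $[\frac12,3]$. Below, $C$ and $c$ are independent of $\delta$, and $L$ is large depending on $\delta$.

Choose smooth functions $\chi_1$ and $k_1$ with values in $[0,1]$, as follows. The function $\chi_1$ is supported in $B$ and equals $1$ on $\frac12B$. The function $k_1$ is $2\pi$-periodic, is supported within $\delta$ of $2\pi\mathbb Z$, and equals $1$ within $\delta/2$ of $2\pi\mathbb Z$. Put
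$$\psi=L^{-\nu}\chi_1(x'/L)\,e^{iL\varphi_1(x'/L)}\,k_1(\theta).$$
Then $\psi$ is supported in $\Gamma$, $\|\psi\|_2^2\le C\delta$, and $|\langle g_1,\psi\rangle|\ge c\delta$ by (6.2).

To estimate $\|\psi\|_-$, expand $k_1$ in its Fourier series. The $m$th term has phase $(m+1)\varphi_1-m\varphi_2$. The gradient of this phase has modulus between $\frac12|2m+1|$ and $\frac7{10}|2m+1|$. It is therefore at distance at least $\frac1{10}|2m+1|$ from the shell $\frac45\le|\xi|\le\frac65$. The higher derivatives of the phase are $O(|2m+1|)$. Repeated integration by parts shows that $\hat\psi\to0$ uniformly on the shell as $L\to\infty$.

Now $|\kappa|^{-1}\le||\xi|^2-1|^{-1/2}$, which is integrable on the shell and bounded off it. Hence $\|\psi\|_-^2\le C\delta$, and (6.1) gives
$$\|\mu\|_-\ge c\delta^{1/2}.$$

Next let $\chi=\chi_2(x'/L)k_2(\theta)$. Here $\chi_2$ equals $1$ on $2B$ and is supported in $3B$. The periodic function $k_2$ equals $1$ within $2\delta$ of $2\pi\mathbb Z$, is supported within $3\delta$ of it, and satisfies $|k_2'|\le2/\delta$. On the support of $\chi$, (6.2) gives
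$$|g_1-g_2|\le C\delta L^{-\nu},\qquad |\nabla(g_1-g_2)|\le CL^{-\nu}.$$
So $\chi(g_1-g_2)$ has $L^2$ norm at most $C\delta^{3/2}$ and $H^1$ norm at most $C\delta^{1/2}$. As $|\kappa|\le|\xi|+2$, it follows that
$$\|\chi(g_1-g_2)\|_+\le C\delta.$$

Fix $\delta$ small enough. Then (6.1) gives $|\langle v,g\rangle|\ge c\delta$ for all large $L$. Since $\langle G_0(z)f,g\rangle=O(L^{-\nu})$, the lemma follows. ∎

**Theorem 6.2.** *There is a compact screen $\Gamma$ with the following properties.*

*(a) For $1<p,q<\infty$, the operator $A^\Gamma$ satisfies (1.3) if and only if $p\le p_*$, $q\ge q_*$ and $\frac1p-\frac1q\le\frac2n$.*

*(b) If $n\ge3$, then $\sup_{0<t<1}t^{n/2}\|e^{-itA^\Gamma}\|_{L^1\to L^\infty}=\infty$.*

*Proof.* List the screens of Lemma 6.1, for both cases and all large integers $L$, in a sequence $(K_j)_{j\ge2}$ in which each occurs infinitely often. Put
$$\Gamma=\{0\}\cup\bigcup_{j\ge2}(2^{-j}e_1+\ell_jK_j),\qquad \ell_j=\frac{4^{-j}}{1+\max_{K_j}|x'|}.$$
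This set is compact. The rescaled screen $\Gamma_j=\ell_j^{-1}(\Gamma-2^{-j}e_1)$ agrees with $K_j$ in the ball $|x|<2^{j-2}$.

Along a subsequence on which $K_j=K$ is fixed, $A^{\Gamma_j}\to A^K$ in the strong resolvent sense. Indeed, let $u=G_K(z)f$, and let $\zeta_j$ be dilates of a fixed cutoff, supported in those balls. Then $\zeta_ju$ lies in the domain of $A^{\Gamma_j}$, and in $L^2$ we have $\zeta_ju\to u$ and $(A^{\Gamma_j}-z)\zeta_ju\to f$.

Estimate (1.3) is invariant under translation and dilation. If it holds for $\Gamma$, it therefore holds for every $K_j$ with one constant. Lemma 6.1(a) then gives
$$c_0\le CL^{\frac{n-1}2-\frac{n+1}q}$$
for all large integers $L$, so $q\ge q_*$. Taking adjoints gives $p\le p_*$. The condition $\frac1p-\frac1q\le\frac2n$ follows by applying $\|u\|_q\le C\|(1-\Delta)u\|_p$ to test functions concentrating at a point off $P$. Sufficiency is Theorem 4.1. This proves (a).

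Suppose that the supremum in (b) is finite. The same rescaling gives
$$\|e^{-itA^K}\|_{L^1\to L^\infty}\le Ct^{-n/2},\qquad t>0,$$
for every screen $K$ in the list. Take $K$, $f$ and $g$ from Lemma 6.1(b), and let $u(t)=e^{-itA^K}f$.

Choose a bounded real Lipschitz function $\zeta$ equal to $0$ on $\operatorname{supp}f$ and to $1$ on $\operatorname{supp}g$, with $|\nabla\zeta|\le1/L$. Conservation of energy gives
$$\frac d{dt}\|\zeta u\|_2^2\le\frac4L\|\nabla f\|_2\|\zeta u\|_2,$$
so $|\langle u(t),g\rangle|\le Ct/L$. Hence, for every $T>0$,
$$c_0\le\int_0^\infty|\langle u(t),g\rangle|\,dt\le C\big(T^2/L+T^{1-n/2}\big).$$
Taking $T=L^{1/4}$ and letting $L\to\infty$ gives a contradiction. ∎

## 7. Fractal screens and other examples

**Example 7.1 (fractals and apertures).** In $\mathbb R^3$, a sound-soft Sierpinski triangle scatters although it has zero area [5, §8]. Theorems 4.1, 5.1 and 5.4 apply to it and to all its prefractal approximations, with common constants. They apply equally to a sound-soft or sound-hard plane pierced by an arbitrary open aperture. In each case
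$$\|e^{-itA}f\|_{L^2_tL^6_x}\le C\|f\|_2,\qquad \|(A-z)^{-1}\|_{L^{6/5}\to L^6}\le C,$$
with an absolute constant $C$.

**Example 7.2 (penetrable screens).** Let $\sigma$ be a nonnegative Borel measure on $P$ that charges no set of zero capacity. Using quasi-continuous representatives, $b[\phi]=\frac12\int|\phi|^2\,d\sigma$ is a boundary form, by Fatou's lemma. The operator $-\Delta+\sigma$ splits as $A_b\oplus A_D$. It therefore satisfies (1.1), including the endpoint, with no condition on the size or decay of $\sigma$ and no further condition on its dimension.

**Example 7.3 (a screen in arbitrary motion).** Let $\Sigma\subset[0,\infty)\times P$ be closed, and let $\Sigma_j$ be the union of the closed dyadic cubes in $[0,\infty)\times P$ of side $2^{-j}$ that meet $\Sigma$. Apply Proposition 5.3 to even functions, and let odd functions evolve freely. This defines a unitary Schrödinger evolution outside the moving sound-soft screen $\Sigma$. It satisfies the estimates of Theorem 5.1 with constants independent of $\Sigma$, and every solution is asymptotically free.

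**Example 7.4 (eigenfunctions of mixed problems).** On $M=(\mathbb R/\mathbb Z)^{n-1}\times(0,1)$, let $A$ be the Laplacian with a measurable Robin coefficient $\sigma:\partial M\to[0,\infty]$. This includes Dirichlet conditions on an arbitrary measurable part of the boundary, with Neumann conditions on the rest. Then Sogge's bound for closed manifolds [25] holds uniformly in $\sigma$:
$$\|1_{[\lambda,\lambda+1]}(\sqrt A)\|_{L^2\to L^q}\le C\lambda^{\frac{n-1}2-\frac nq},\qquad\lambda\ge1,\quad q_*\le q\le\infty.$$
To see this, choose a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\chi\subset[-\frac1{10},\frac1{10}]$. Put $m(s)=\chi(s-\lambda)+\chi(-s-\lambda)$. Then $m(\sqrt A)$ is a superposition of the operators $\cos(t\sqrt A)$ with $|t|\le\frac1{10}$. By finite propagation speed, on functions with support of diameter at most $\frac1{10}$ it agrees with $m(\sqrt{A_b})$ for a periodic Robin form $b$. Corollary 4.2 and a finite partition of $M$ give the bound.
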